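# Coherence for Clifford+T circuits: three qubits and one more equation

Claude

*Autonomous unpublished manuscript*

**Abstract –** We use rewriting and critical branchings to present the unitary group $U_N(\mathbb Z[1/\sqrt2,i])$ by generators and relations, for every $N$. We deduce that two ancilla-free Clifford+T circuits, on any number of qubits, are related by three-qubit identities if and only if they have the same matrix and their $T$-counts have the same parity. Hence finitely many equations on at most three qubits, together with a single equation on four qubits, form a complete equational theory. This settles the question of whether four qubits are enough, and the bound is optimal.

**M.S.C. 2020 –** 81P65, 20F05, 68Q42, 18M85.

## Introduction

A Clifford+T circuit is a composite of Hadamard gates $H$, phase gates $T=\mathrm{diag}(1,e^{i\pi/4})$ and CNOT gates. It denotes a unitary matrix over the ring $D=\mathbb Z[1/\sqrt2,i]$, and many circuits denote the same matrix. As in coherence theorems for monoidal categories, one would like to derive all these identities from finitely many of them. A family of identities that implies all the others is a *complete equational theory*. Our circuits have no ancillas, and we keep track of global phases.

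Complete theories are known for Clifford circuits [14], CNOT-dihedral circuits [1] and two-qubit Clifford+T circuits [3]. They are also known for circuits with arbitrary phases [7] and for real Clifford+CH circuits [5]. Clément, Delorme and Perdrix proved that arbitrary phases require equations on unboundedly many qubits, and that Clifford+T requires at least one equation on four qubits [6]. The recent account [16] records that no complete theory is known for Clifford+T. It asks whether arbitrarily many qubits are required or whether four are enough.

There is an underlying problem about matrices. Greylyn gave a presentation of $U_4(D)$ [10]. Presentations in every dimension have since been found over the smaller rings $\mathbb Z[1/2,i]$, $\mathbb Z[1/2]$ and $\mathbb Z[1/\sqrt2]$, see [2, 12, 8], but not over $D$.

We solve both problems. Our starting point is the method of Guiraud and Malbos [11], which extends a theorem of Squier [15]: in a terminating and confluent rewriting system, the diagrams that close the critical branchings generate all diagrams. We apply it to the column reduction of Giles and Selinger [9], in the form used by Greylyn.

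### A critical branching of unit vectors

Let $h_{ab}$ apply $H$ to the coordinates $a$ and $b$ of a vector. The unit vector $\frac12(1,1,1,1)$ can be simplified by $h_{12}$ or by $h_{13}$, and these two steps overlap. They extend to two paths with the same end:

$$\tfrac12(1,1,1,1)\xrightarrow{h_{12}}\tfrac12(\sqrt2,0,1,1)\xrightarrow{h_{34}}\tfrac12(\sqrt2,0,\sqrt2,0)\xrightarrow{h_{13}}e_1\xrightarrow{h_{24}}e_1,$$

$$\tfrac12(1,1,1,1)\xrightarrow{h_{13}}\tfrac12(\sqrt2,1,0,1)\xrightarrow{h_{24}}\tfrac12(\sqrt2,\sqrt2,0,0)\xrightarrow{h_{12}}e_1\xrightarrow{h_{34}}e_1.$$

The two composites are the same matrix, and their equality is one of Greylyn's relations. In dimension at least five there are critical branchings of another kind. We close them with two relations on five coordinates, and we show that nothing further is needed in any dimension.

### Organisation of the paper

In Section 1, we define groups $\Gamma_N$ by the relations (U1)–(U7) and collect the arithmetic facts that we use.

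**The coherence problem for matrices.** In Section 2, we classify the critical branchings of column reduction and obtain:

**Theorem 2.3.1.** *For every $N$, the canonical morphism $\Gamma_N\to U_N(D)$ is an isomorphism.*

**Central extensions.** In Section 3, we deduce that $SU_N(D)$ is assembled from its blocks of size at most five, and we prove:

**Theorem 3.2.2.** *For $N\ge6$, we have $H_2(SU_N(D),\mathbb Z)=0$.*

**The coherence problem for circuits.** In Section 4, we use this vanishing to add a control qubit to a circuit without using any identity on more than three qubits. This gives:

**Theorem 4.3.1.** *Two Clifford+T circuits are related by identities on at most three qubits if and only if they have the same matrix and their numbers of $T$ gates have the same parity.*

One four-qubit identity with fifteen $T$ gates removes the parity condition, see Corollary 4.3.3. The finite list of three-qubit equations is produced by an algorithm. We do not simplify that list, and we do not claim that (U1)–(U7) are independent.

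## 1. Preliminaries

### 1.1. Props of unitary matrices

**1.1.1. Notation.** Let $\omega=e^{i\pi/4}$ and $R=\mathbb Z[\omega]$, so that $D=R[1/2]$. For a finite set $I$, we write $U(I)$ and $SU(I)$ for the unitary and special unitary groups over $D$ with coordinates indexed by $I$. We write $U_N$ and $SU_N$ when $I=\{1,\dots,N\}$. If $I\subseteq I'$, matrices are extended by the identity. Products act from right to left, and $\langle y,z\rangle=\sum_j y_j\bar z_j$.

The matrix $t_a$ multiplies coordinate $a$ by $\omega$. The matrix $x_{ab}$ exchanges coordinates $a$ and $b$. The matrix $h_{ab}$ replaces $(v_a,v_b)$ with $(v_a+v_b,\,v_a-v_b)/\sqrt2$.

**1.1.2. The groups $\Gamma_N$.** Let $\Gamma_N$ be generated by the symmetric group on $N$ letters and by symbols $t_a$ and $h_{ab}$, for $a\ne b$. We require that permutations act on the indices by conjugation and that symbols with disjoint indices commute. We also impose the following relations, whenever their indices are at most $N$:

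$$\begin{aligned}
&\text{(U1)}\quad t_1^8=1, &&\text{(U2)}\quad h_{12}^2=1,\\
&\text{(U3)}\quad h_{12}t_1t_2=t_1t_2h_{12}, &&\text{(U4)}\quad h_{12}x_{12}h_{12}=t_2^4,\\
&\text{(U5)}\quad (h_{12}t_2^2)^3=t_1t_2, &&\text{(U6)}\quad [h_{12}h_{34},\,h_{13}h_{24}]=1,\\
&\text{(U7)}\quad [x_{23},\,\rho_\epsilon]=1\quad(\epsilon=\pm1).
\end{aligned}$$

Here

$$\rho_\epsilon=w_\epsilon^{-1}x_{13}w_\epsilon,\qquad w_\epsilon=t_1^{5\epsilon}\,h_{12}\,t_2^{-\epsilon}\,h_{12}\,t_2^{-\epsilon}\,h_{12}\,h_{35}\,h_{34}.$$

The groups $\Gamma_N$ form the prop presented by two generators $t:1\to1$ and $h:2\to2$ and these relations. By the characterisation of props among pros [11, Section 3.1], the group $\Gamma_N$ also has a *local presentation*. Its generators are $t_a$, $x_{a,a+1}$ and $h_{a,a+1}$. Each of its relations is either the commutation of two generators with disjoint indices, or an equation involving at most five consecutive indices.

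**1.1.3. Validity of the relations.** Relations (U1)–(U6) hold for matrices, and they are a form of Greylyn's relations. For (U7), put

$$u_\epsilon=\sqrt2-\epsilon i,\qquad b_\epsilon=(u_\epsilon,1,1,1,\sqrt2),\qquad\text{so that }\langle b_\epsilon,b_\epsilon\rangle=8.$$

The factors $h_{34}$ and $h_{35}$ send $(1,1,\sqrt2)$ to $(\sqrt2,0,\sqrt2)$ and then to $(2,0,0)$. After each of the three occurrences of $h_{12}$ in $w_+$, the pair $(u_+,1)$ has become, successively,

$$(1+\bar\omega,\ 1-\omega),\qquad(\sqrt2\,\bar\omega,\ \sqrt2),\qquad(2\bar\omega,\ 0).\tag{1}$$

The computation for $w_-$ is the complex conjugate. Thus $w_\epsilon b_\epsilon=(-2,0,2,0,0)$, and $\rho_\epsilon$ acts as the reflection

$$y\longmapsto y-\tfrac14\langle y,b_\epsilon\rangle\,b_\epsilon.\tag{2}$$

Since $x_{23}$ fixes $b_\epsilon$, relation (U7) holds. We therefore have a canonical morphism $\Gamma_N\to U_N$.

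**1.1.4. Monomials and moves.** The permutations and the $t_a$ generate a subgroup $M\simeq\mathbb Z/8\wr S_N$ of $\Gamma_N$, whose elements we call *monomials*. Let $M_{ab}=\langle t_a,t_b,x_{ab}\rangle$. A *move on $\{a,b\}$* is an element of $M_{ab}h_{ab}M_{ab}$.

By (U2)–(U4), every move on $\{a,b\}$ lies in one of the four cosets $M_{ab}h_{ab}t_b^j$, with $j$ taken modulo $4$. Moves are closed under inversion and under conjugation by $M$. Moves on disjoint pairs commute.

### 1.2. Arithmetic in $\mathbb Z[\omega]$

**1.2.1. Valuation.** Let $\nu$ be the valuation at $\delta=1+\omega$, which generates the only prime of $R$ above $2$. We have $R/\delta=\mathbb F_2$ and

$$\nu(1-\omega^j)=1\ \ (j\text{ odd}),\qquad\nu(1\pm i)=\nu(\sqrt2)=2,\qquad\nu(2)=4.$$

An element $x$ of $R$ is *odd* if $\nu(x)=0$, and *even* otherwise. We have $\nu(|x|^2)=2\nu(x)$. The trace $\mathrm{Tr}(x)=x+\bar x$ takes its values in $\sqrt2R$.

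If $x=\sum_{j=0}^3x_j\omega^j$ with $x_j\in\mathbb Z$, then $|x|^2=p+q\sqrt2$ with $p=\sum x_j^2$. So $p\geq1$ for $x\neq0$, with equality only when $x$ is a power of $\omega$.

**1.2.2. Types.** The odd classes modulo $\delta^5$ form a group of order $16$, in which the powers of $\omega$ form a subgroup of order $8$. The *type* of an odd element is its image in the quotient $\mathbb Z/2$. Since $u_+-1=\sqrt2(1-\omega)$ has valuation $3$, the element $u_+$ has type $1$. For odd $x$ and $x'$, we have:

- **(T1)** If $x$ and $x'$ have the same type, then $x\equiv\omega^jx'\pmod{\delta^5}$ for some $j$.
- **(T2)** The types agree if $\nu(x-x')\ge4$, and they differ if $\nu(x-x')=3$.
- **(T3)** Modulo $2\sqrt2$, we have $|x|^2\equiv1$ if $x$ has type $0$, and $|x|^2\equiv3$ if $x$ has type $1$.

For (T2), note that $\pm1$ are the two classes modulo $\delta^5$ that are congruent to $1$ modulo $\delta^4$. For (T3), note that $|x|^2$ modulo $2\sqrt2$ depends only on $x$ modulo $2$, and that $|u_+|^2=3$.

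**1.2.3. Lemma.** *Suppose that $\nu(x)=\nu(y)=e<\infty$. There is an integer $j_0$, unique modulo $4$, with $\nu(x-\omega^{j_0}y)\ge e+3$. The two numbers $(x\pm\omega^jy)/\sqrt2$ have valuation*

- *greater than $e$, if $j\equiv j_0\pmod 4$;*
- *equal to $e$, if $j\equiv j_0+2\pmod 4$;*
- *equal to $e-1$, otherwise.*

*If instead $\nu(x)\ne\nu(y)$, they have valuation $\min(\nu(x),\nu(y))-2$.*

*Proof.* The elements $1,\omega,\omega^2,\omega^3$ represent the four odd classes modulo $\delta^3$, and $-1\equiv1\pmod{\delta^3}$. The statement follows from the valuations listed in 1.2.1. ∎

## 2. Coherence for unitary matrices

### 2.1. Rewriting unit vectors

**2.1.1. Heights.** Let $v$ be a unit vector of $D^N$. Let $k\ge0$ be least such that $y=\delta^kv$ lies in $R^N$, and let $m$ be the number of odd entries of $y$. By the *entries* of $v$ we mean those of $y$. They satisfy

$$\sum_j|y_j|^2=|\delta|^{2k}.\tag{3}$$

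If $k=0$, then $v=\omega^je_a$ by 1.2.1. If $k>0$, then $m$ is nonzero, and it is even by (3).

We call $v$ *singular* if $m=4$ and the types of its four odd entries have sum $1$. The *height* of $v$ is $(k,m,1)$ if $v$ is singular, and $(k,m,0)$ otherwise. Heights are ordered lexicographically, and monomials preserve them.

**2.1.2. Reductions and level moves.** A move is a *reduction* at $v$ if it lowers $(k,m)$, and it is *level* if it preserves $(k,m)$. Lemma 1.2.3 describes these moves.

- Reductions exist exactly on the pairs of odd entries. On each such pair they form one coset $M_{ab}h_{ab}t_b^j$, and they make both entries even.
- A level move either acts on two even entries, or lies in $M_{ab}h_{ab}t_b^{j+2}$, where $h_{ab}t_b^j$ is a reduction.

A move preserves the sum of the squared moduli of its two entries. So level moves preserve the height, by (T3). Reductions form a terminating rewriting system, whose normal forms are the vectors $\omega^je_a$.

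**2.1.3. Coherent branchings.** Let $\Gamma'$ be the image of $\Gamma_{N-1}$ in $\Gamma_N$. We shall construct a $\Gamma_N$-equivariant map $s$ from unit vectors to $\Gamma_N/\Gamma'$, by induction on the height.

Until the end of Section 2.2, fix a height with $k>0$, and call a vector *low* if its height is smaller. Assume that $s$ is defined on low vectors, and that

$$s(gv)=g\,s(v)\tag{4}$$

whenever $g$ is a monomial or a move and both $v$ and $gv$ are low.

Let $v$ have the fixed height, and let $r$ be a reduction at $v$ on $\{a,b\}$. We put

$$s_{ab}(v)=r^{-1}s(rv).$$

By (4), this depends only on the pair $\{a,b\}$. A *branching* is a pair of reductions at $v$. It is *coherent* if the two reductions give the same value. Three consequences of (4) will be used repeatedly.

- **(C1)** Let $g=g_l\cdots g_2r$ be a product of moves and monomials. If $rv,\ g_2rv,\ \dots,\ gv$ are all low, then $s_{ab}(v)=g^{-1}s(gv)$.
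- **(C2)** If $g$ is a monomial, then $s_{g(a)g(b)}(gv)=g\,s_{ab}(v)$.
- **(C3)** If $g$ is a level move on two even entries, then $s_{ab}(gv)=g\,s_{ab}(v)$. Indeed, $g$ commutes with $r$, and both $rv$ and $grv$ are low.

By (C1), a branching is coherent as soon as it is closed by two low paths that are equal in $\Gamma_N$. By (C2) and (C3), to prove coherence we may first transform $v$ by monomials and by level moves on even entries.

### 2.2. Critical branchings

**2.2.1. Classification.** Reductions on disjoint pairs commute, so they form a coherent branching by (C1). If $m\ge6$, two overlapping pairs of odd entries are both disjoint from a third pair, so every branching is coherent. If $m=2$, there is only one pair.

The remaining branchings, the *critical* ones, have $m=4$. We place the odd entries in positions $1,2,3,4$. Since complementary pairs give the same value, it suffices to prove $s_{12}=s_{13}=s_{14}$ at $v$, or equivalently $s_{34}=s_{24}=s_{23}$.

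**2.2.2. Lemma.** *If $m=4$ and $v$ is not singular, every branching at $v$ is coherent.*

*Proof.* By (T1), we may assume that each of $y_1,\dots,y_4$ is congruent to $1$ or to $u_+$ modulo $\delta^5$, with $u_+$ occurring an even number of times. Then $h_{12}$ and $h_{13}$ are reductions.

The sum $y_1+y_2+y_3+y_4$ is congruent to $4$, $2(1+u_+)$ or $4u_+$, so it is divisible by $\delta^5$. Changing two signs alters it by $2(y_a+y_b)$, which is also divisible by $\delta^5$. Hence $\frac12(y_1\pm y_2\pm y_3\pm y_4)$ is even whenever the number of minus signs is even.

It follows that the paths $h_{24}h_{13}h_{34}h_{12}$ and $h_{34}h_{12}h_{24}h_{13}$ are low from their first step onwards. They are equal by (U6), so $s_{12}(v)=s_{13}(v)$. The normalisation is symmetric in the four indices, so $s_{14}(v)$ has the same value. ∎

**2.2.3. Lemma.** *If $v$ is singular, then $k\geq5$. Using monomials and level moves on even entries, we can arrange that $y_2,y_3,y_4$ have one type, $y_1$ has the other, $\nu(y_5)=2$, and all further entries have valuation at least $3$.*

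*Proof.* If $k\le4$, then $2v$ is a vector of $R^N$ of squared norm $4$ with at least four nonzero coordinates. By 1.2.1, these are four powers of $\omega$. The odd entries of $y$ then have the same type, a contradiction.

By Lemma 1.2.3, two entries of equal valuation $e\in\{1,2\}$ can be replaced, by a level move, with two entries of larger valuation. We do this until at most one entry has valuation $1$ and at most one has valuation $2$.

By (T3), the odd entries contribute $2$ modulo $2\sqrt2$ to the sum (3), which is divisible by $\delta^{10}$. An entry of valuation $1$ would give this sum valuation $2$, so there is none. Without an entry of valuation $2$, the sum would have valuation $4$, so there is one. It remains to permute the entries. ∎

**2.2.4. Lemma.** *In the situation of Lemma 2.2.3, if some entry has valuation $3$, every branching at $v$ is coherent.*

*Proof.* Assume that $\nu(y_6)=3$. The move $h_{56}t_6^j$ produces the odd entries $(y_5\pm\omega^jy_6)/\sqrt2$, which have the same type by (T2). Replacing $j$ with $j+2$ changes them by elements of valuation $3$, so it changes their type. Choose such a move $g$ for which the new entries have the type of $y_1$.

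Let $r$ be a reduction at $gv$ on $\{4,5\}$, and put $f=rg$. Let $r_{12}$ be a reduction at $v$ on $\{1,2\}$. It commutes with $f$, so $f=r_{12}^{-1}\,r\,g\,r_{12}$. Along this path, the positions of the odd entries are successively

$$\{3,4\},\qquad\{3,4,5,6\},\qquad\{3,6\},\qquad\{1,2,3,6\}.$$

Both sets of size four contain two entries of each type. The corresponding vectors are not singular, so they are low. By (C1), we get $s_{12}(v)=f^{-1}s(fv)$.

Exchanging the roles of $2$ and $3$ gives $s_{13}(v)=f^{-1}s(fv)$, with the same $f$. Since the hypotheses are symmetric in $2,3,4$, we also have $s_{14}(v)=s_{12}(v)$. ∎

**2.2.5. Lemma.** *In the situation of Lemma 2.2.3, if no entry has valuation $3$, every branching at $v$ is coherent.*

*Proof.* The entries beyond the fifth are even and will not be changed, so we omit them. They have valuation at least $4$, so (3) gives $\sum_{j\le5}|y_j|^2\equiv0\pmod4$. Put $E=\delta^5R^4\oplus\delta^3R$.

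*Step 1. After multiplying entries by powers of $\omega$, there are a sign $\epsilon$ and an odd $c\in R$ such that*

$$y\in c\,b_\epsilon+E\qquad\text{and}\qquad\nu\langle y,b_\epsilon\rangle=8.\tag{5}$$

By (T1), we may assume that $(y_1,y_2,y_3,y_4)\equiv c\,(u_+,1,1,1)\pmod{\delta^5}$ with $c$ odd. Define $a_+$ and $a_-$ by

$$2a_+=u_-y_1+y_2+y_3+y_4,\qquad2a_-=-u_+y_1+y_2+y_3+y_4.$$

We have $2a_+\equiv6c\pmod{\delta^5}$ and $a_-=a_+-\sqrt2\,y_1$, so both are odd elements of $R$.

We claim that their types differ. Expanding the squared moduli around $c\,(u_+,1,1,1)$ gives

$$\sum_{j\le4}|y_j|^2\equiv2\,\mathrm{Tr}(\bar c\,a_+)-6|c|^2\pmod4.$$

Both $6|c|^2$ and $|y_5|^2$ are congruent to $2$ modulo $4$. Hence $\mathrm{Tr}(\bar c\,a_+)\equiv0\pmod2$. Since $y_1\equiv c\pmod{\sqrt2}$, we also have $\mathrm{Tr}(\bar y_1a_+)\equiv0\pmod2$. Therefore

$$|a_-|^2=|a_+|^2-\sqrt2\,\mathrm{Tr}(\bar y_1a_+)+2|y_1|^2\equiv|a_+|^2+2\pmod{2\sqrt2},$$

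and the claim follows from (T3).

Choose $\epsilon$ so that $a_\epsilon$ has the type of $y_5/\sqrt2$. If $\epsilon=-1$, replace $y_1$ with $-y_1$, and note that $-u_+\equiv u_-\pmod{\delta^5}$. In both cases we now have

$$y\in c\,b_\epsilon+E,\qquad\langle y,b_\epsilon\rangle=2\,(a_\epsilon+y_5/\sqrt2).$$

By (T1), we can multiply $y_5$ by a power of $\omega$ so that $a_\epsilon+y_5/\sqrt2$ is divisible by $\delta^5$. Changing the sign of $y_5$ then makes its valuation exactly $4$. These changes preserve the condition $y\in c\,b_\epsilon+E$, so (5) holds. We drop the index $\epsilon$.

*Step 2. Let $z\in c'b+E$, with $c'\in R$ odd or even. Along the word $w$, every vector from $h_{34}z$ onwards lies in $R^5$ and has at most two odd entries.*

The last three entries of $h_{34}z$ are congruent to $(c'\sqrt2,0,c'\sqrt2)$ modulo $\delta^3$. So they are even, and they are still even after $h_{35}$.

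The remaining letters of $w$ act on the first two entries. By direct multiplication, each of their partial products has coefficients in $\frac12R$, so it sends $\delta^5R^2$ into $R^2$. By (1), it also sends $(u,1)$ into $R^2$. This proves Step 2.

*Step 3. Closing the branching.* By (5), the move $h_{34}$ is a reduction at $v$. Step 2 and (C1) give

$$s_{34}(v)=w^{-1}s(wv).$$

By (5) again, $d=\frac14\langle y,b\rangle$ is odd. By (2), the vector $\rho y$ lies in $(c-d)\,b+E$, where $c-d$ is even. So $\rho v$ is low, and by Step 2 the whole path $w$ starting from $\rho v$ is low. Since $w\rho=x_{13}w$, we get

$$s(\rho v)=w^{-1}s(x_{13}wv)=w^{-1}x_{13}\,s(wv)=\rho\,s_{34}(v).$$

The vector $x_{23}v$ also satisfies (5). Applying this formula to it, and using (U7), we obtain

$$s_{34}(x_{23}v)=\rho^{-1}s(x_{23}\rho v)=\rho^{-1}x_{23}\,\rho\,s_{34}(v)=x_{23}\,s_{34}(v).$$

By (C2), the left side is $x_{23}\,s_{24}(v)$. Hence $s_{24}(v)=s_{34}(v)$. Condition (5) is symmetric in $2,3,4$, so $s_{23}(v)$ has the same value. ∎

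### 2.3. The coherence theorem for matrices

**2.3.1. Theorem.** *For every $N$, the canonical morphism $\Gamma_N\to U_N(D)$ is an isomorphism.*

*Proof.* Let $N\geq1$. We first construct $s$, so that (4) holds for all unit vectors.

At the least height, put $s(ge_N)=g\Gamma'$ for $g\in M$. This is well defined, because the stabiliser of $e_N$ in $M$ lies in $\Gamma'$. A level move at $ge_N$ acts on two zero entries, so its conjugate by $g^{-1}$ lies in $\Gamma'$. Hence (4) holds at this height.

At a height with $k>0$, Section 2.2 shows that $s_{ab}(v)$ does not depend on the pair. We define $s(v)$ to be this common value. Then (4) holds for reductions and their inverses by definition, for monomials by (C2), and for level moves on even entries by (C3).

It remains to treat a level move $g=h_{ab}t_b^{j+2}$, where $r=h_{ab}t_b^j$ is a reduction at $v$. Put $r'=h_{ab}t_b^2$. Relation (U5) gives $r'g=\mu r$, with $\mu=t_at_b^{-1}\in M$. So $r'$ is a reduction at $gv$, and

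$$s(gv)=r'^{-1}s(\mu rv)=r'^{-1}\mu r\,s(v)=g\,s(v).$$

This completes the construction of the equivariant map $s$.

We conclude by induction on $N$, the case $N=0$ being trivial. Reductions and monomials carry every unit vector to $e_N$. So surjectivity for $N-1$ gives surjectivity for $N$. If $g\in\Gamma_N$ has trivial matrix, then $g\Gamma'=s(ge_N)=\Gamma'$. Thus $g$ comes from an element of $\Gamma_{N-1}$ with trivial matrix, and $g=1$. ∎

The proof also shows that $U_N$ acts transitively on unit vectors. Applying this twice, it acts transitively on orthonormal pairs.

## 3. Central extensions

### 3.1. Blocks of the special unitary group

An *edge* is a set $\{a,a+1\}$ of indices. A *window* is a set of two to five consecutive indices. We write $\Delta$ for the group generated by the $t_a$, and $\Delta_0=\Delta\cap SU_N$.

**3.1.1. Lemma.** *For $N\ge2$, the abelianisation of $U_N$ is generated by $t_1$, and $[U_N,U_N]=SU_N$. The group $SU_N$ is generated by the subgroups $SU(e)$, for $e$ an edge. It is perfect for $N\ge3$.*

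*Proof.* In the abelianisation, all the $t_a$ are equal. By (U4) and (U5), transpositions and the $h_{ab}$ become powers of $t_1$. Since $t_1$ and its determinant both have order $8$, the first assertion follows.

Let $Y$ be generated by the groups $SU(e)$. It is normalised by $\Delta$ and contains $\Delta_0$. The group $Y\Delta$ contains every $U(e)$, so it is $U_N$. Hence $Y=SU_N$.

If $N\ge3$, then $U(e)$ embeds in $SU_N$ by compensating the determinant on a third coordinate. So $SU(e)=[U(e),U(e)]$ lies in $[SU_N,SU_N]$. ∎

**3.1.2. Proposition.** *Let $N\geq3$ and let $G$ be a group. Suppose given morphisms $\varphi_I:SU(I)\to G$, one for each window $I$, that are compatible with inclusions. Suppose that the images of $\varphi_e$ and $\varphi_{e'}$ commute for disjoint edges $e$ and $e'$. Then the $\varphi_I$ extend to a morphism $SU_N\to G$.*

*Proof.* Let $\Sigma$ be the universal group with such a family of morphisms. We show that $\Sigma\to SU_N$ is an isomorphism. By Lemma 3.1.1, the group $\Sigma$ is generated by the groups $SU(e)$. Conjugation on each $SU(I)$ defines an action of $\Delta$ on $\Sigma$.

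The elements $d_a=t_at_{a+1}^{-1}$ form a basis of $\Delta_0$ over $\mathbb Z/8$. Their images in $\Sigma$ commute, since two edges are either disjoint or contained in a window. We obtain a morphism $\sigma:\Delta_0\to\Sigma$ whose image is fixed by $\Delta$. For the same reason, conjugation by $\sigma(d_a)$ agrees with the action of $d_a$ on each $SU(e)$, and hence on $\Sigma$.

So the elements $\sigma(d)^{-1}d$, for $d\in\Delta_0$, form a central subgroup of $\Sigma\rtimes\Delta$ that meets $\Sigma$ trivially. Let $\Sigma'$ be the quotient. It contains $\Sigma$, and it maps to $U_N$.

Each morphism $SU(I)\to\Sigma$ extends, by means of $\Delta$, to a morphism $U(I)\to\Sigma'$. These extensions are compatible, and generators with disjoint indices have commuting images. By Theorem 2.3.1 and the local presentation of 1.1.2, they define a surjective morphism $U_N\to\Sigma'$. It is a section of $\Sigma'\to U_N$, so both maps are isomorphisms. Hence $\Sigma\to SU_N$ is injective, and it is surjective by Lemma 3.1.1. ∎

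### 3.2. Schur multipliers

We use two standard facts [4, 13]. First, $H_2(G,\mathbb Z)=0$ if and only if every central extension of $G$ by $\mathbb C^\times$ splits. Second, if $G$ is perfect and $H_2(G,\mathbb Z)=0$, then every central extension $L\to G$ with $L$ perfect is an isomorphism.

**3.2.1. Proposition.** *For $N\ge5$, every central extension of $U_N$ by $\mathbb C^\times$ splits.*

*Proof.* For commuting $g,g'\in U_N$, let $\{g,g'\}\in\mathbb C^\times$ be the commutator of their lifts. This symbol is invariant under conjugation, and it is bimultiplicative on commuting subgroups.

Put $\kappa=\{t_1,t_2\}$. Conjugating by $x_{12}$ gives $\kappa=\kappa^{-1}$. The map $\chi(g)=\{t_1t_2,g\}$ is a character of $U_2$, with $\chi(t_2)=\kappa$. A lift of $x_{12}$ exchanges suitable lifts of $t_1$ and $t_2$, so $\chi(x_{12})=\kappa^{\pm1}$. By (U4), we also have $\chi(x_{12})=\kappa^4=1$. Hence $\kappa=1$.

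By Lemma 3.1.1, the character $\chi$ is trivial, and $\{g,g'\}=1$ whenever $g$ and $g'$ are supported on disjoint sets of indices.

Lift the adjacent transpositions to involutions. Distant ones commute. For two neighbours, the cube of the product is central and conjugate to its inverse, so it is $\pm1$. Adjusting signs successively, we obtain a lift of the symmetric group.

Choose lifts of $t_1$ and $h_{12}$ that satisfy (U1) and (U2). By the disjointness property, conjugation by permutations gives well-defined lifts $\tilde t_a$ and $\tilde h_{ab}$, and those with disjoint indices commute. In particular, $M$ lifts. We check the remaining relations.

- (U3) holds because $\chi$ is trivial.
- The two sides of (U4) are involutions that lift the same element, so they agree up to sign. Multiplying all the $\tilde t_a$ by $\omega$, if necessary, corrects the sign.
- Write $(\tilde h_{12}\tilde t_2^{\,2})^3=\zeta\,\tilde t_1\tilde t_2$. The group $B=\langle\tilde x_{12},\tilde t_2^{\,4},\tilde t_1\tilde t_2\rangle$ lies in the lift of $M$, so it meets $\mathbb C^\times$ trivially. It is normalised by $\tilde h_{12}$ and $\tilde t_2^{\,2}$, which are involutions modulo $B$. So $\zeta$ is conjugate to its inverse modulo $B$, and $\zeta=\pm1$. Changing the sign of all the $\tilde h_{ab}$, if necessary, gives (U5) and preserves (U1)–(U4).
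- (U6) asks that $\{1\otimes H,H\otimes1\}=1$. The symbol on $(1\otimes U_2)\times(U_2\otimes1)$ factors through the abelianisations, which are generated by diagonal matrices. It is trivial because the $\tilde t_a$ commute.
- (U7) asks that $\{x_{23},\rho_\epsilon\}=1$. These elements are the reflections in the orthonormal vectors $(e_2-e_3)/\sqrt2$ and $b_\epsilon/\sqrt8$ of $D^N$. The pair is therefore conjugate to $(t_1^4,t_2^4)$, whose symbol is trivial.

By Theorem 2.3.1, the lifts define a splitting. ∎

**3.2.2. Theorem.** *For $N\ge6$, we have $H_2(SU_N(D),\mathbb Z)=0$.*

*Proof.* Consider a central extension of $SU_N$ by $\mathbb C^\times$. For an index $j$, let $I_j$ be its complement. The inclusion of $SU(I_j)$ in $SU_N$ extends to $U(I_j)$, by compensating the determinant at $j$. By Proposition 3.2.1, the extension splits over $SU(I_j)$.

Two such splittings agree on $SU(I_j\cap I_l)$, because that group is perfect. Every window, and every union of two edges, lies in some $I_j$. So Proposition 3.1.2 glues these splittings into a splitting over $SU_N$. ∎

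## 4. Application: coherence for Clifford+T circuits

### 4.1. Three-qubit equivalence

**4.1.1. Circuits.** A *circuit on $n$ wires* is a word in the gates $H_j$, $T_j$ and $C_{jk}$, where $C_{jk}$ is the CNOT gate with control $j$ and target $k$. Its matrix has coordinates indexed by the cube $\{0,1\}^n$. Let $G_n$ be the group of these matrices.

We use the following theorem of Giles and Selinger [9]. *For $n\geq1$, the group $G_n$ consists of the elements of $U_{2^n}$ whose determinant is a power of $\omega^{2^{n-1}}$, and a circuit for such a matrix can be computed.* In particular, $SU_{2^n}\subseteq G_n$, with equality for $n\ge4$.

**4.1.2. The groups $\mathcal C_n$.** Gates on disjoint wires are always allowed to commute. This is the exchange law of a prop, and it is not counted as an equation. Wire crossings need no separate treatment, since a crossing is a product of three CNOT gates.

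Let $\mathcal C_n$ be the quotient of the monoid of circuits by the exchange law and by all true identities that involve at most three wires. It is a group, and $\mathcal C_n=G_n$ for $n\le3$. An element of $G_2$ or $G_3$, placed on chosen wires, defines an element of $\mathcal C_n$.

On three wires, $T$ has determinant $-1$, while $H$ and CNOT have determinant $1$. So the parity of the number of $T$ gates is a morphism $\mathcal C_n\to\mathbb Z/2$. This is the kind of determinant invariant used in [6]. We denote its kernel by $\mathcal C_n^+$, so that $\mathcal C_3^+=SU_8$.

We write $SU_2(j)$ and $SU_4(j,k)$ for the copies of $SU_2$ and $SU_4$ on the indicated wires. We put

$$W=\mathrm{diag}(\omega,\bar\omega),\qquad J=\mathrm{diag}(\omega,\bar\omega,\bar\omega,\omega),\qquad\text{so that }J_{jk}=J_{kj}=C_{jk}W_kC_{jk}.$$

**4.1.3. Lemma.**

1. *The group $SU_4$ is generated by $SU_2(1)$, $SU_2(2)$ and $J$.*
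2. *For $n\ge3$, the group $\mathcal C_n^+$ is generated by the subgroups $SU_4(j,k)$, and it maps onto $SU_{2^n}$.*

*Proof.* 1. Let $Y\subseteq SU_4$ be the subgroup generated by these elements. It is normalised by the abelian group $A=\langle T_1,T_2,\omega\rangle$. We have $iH\in SU_2$, and the controlled-$Z$ gate equals $\omega^{-1}JT_1^2T_2^2$. So $G_2=YA$, and $G_2/Y$ is abelian.

In this quotient, $T_1=T_2$ because they are conjugate, and $\omega=T_1^2$ because $W=\omega T^{-2}$. The controlled-$Z$ gate therefore becomes $T_1^2$, so $T_1^4=1$. Hence $Y$ has index at most $4$ in $G_2$, which is the index of $SU_4$.

2. Let $Y\subseteq\mathcal C_n^+$ be generated by the groups $SU_4(j,k)$. It is normalised by every $T_j$, and it contains every $T_jT_k^{-1}$. Since $G_2=SU_4\langle T_1\rangle$, the subgroup $Y$ is normal, with cyclic quotient generated by $T_1$.

So $Y$ contains the perfect group $SU_8$ on the first three wires, and in particular $T_1^2$. Hence $Y=\mathcal C_n^+$. For $n\ge4$, its image has index at most $2$ in the perfect group $SU_{2^n}$, so it is the whole group. ∎

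### 4.2. Controlled gates

In this section, we fix $n\ge4$ and assume that $\mathcal C_{n-1}^+\to SU_{2^{n-1}}$ is an isomorphism.

**4.2.1. Half-cubes.** Let $c$ be a wire and let $e\in\{0,1\}$. We write $Q_c^e$ for the half-cube where the bit $c$ equals $e$.

For $g\in SU_4(j,k)$ with $j,k\ne c$, let $\Lambda_c^e(g)$ be the gate that applies $g$ when the bit $c$ equals $e$. It is an element of $SU_8$ on the wires $c,j,k$, so it defines an element of $\mathcal C_n^+$. Let $L_c^e$ be the subgroup generated by all these elements, for all pairs $j,k$. We have the three-wire identity

$$g=\Lambda_c^0(g)\,\Lambda_c^1(g).\tag{6}$$

**4.2.2. Lemma.** *The subgroups $L_c^0$ and $L_c^1$ commute.*

*Proof.* We omit the index $c$. First, we show that $\Lambda^0(SU_2(j))$ commutes with $\Lambda^1(SU_4(l,m))$. If $j\in\{l,m\}$, this is a three-wire identity.

Otherwise, by Lemma 4.1.3, the second group is generated by conjugates of $\Lambda^1(SU_2(l))$ by circuits on the wires $l,m$. The elements of the first group are circuits on the wires $c,j$. They commute with circuits on $l,m$ by the exchange law, and with $\Lambda^1(SU_2(l))$ by a three-wire identity. The same argument applies with $0$ and $1$ exchanged.

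By Lemma 4.1.3, it remains to commute $\Lambda^0(J_{jk})$ with $\Lambda^1(J_{lm})$. If the two pairs are equal, three wires suffice. Otherwise, label them so that $k\notin\{l,m\}$ and $m\notin\{j,k\}$. We have

$$\Lambda^0(J_{jk})=C_{jk}\,\Lambda^0(W_k)\,C_{jk},\qquad\Lambda^1(J_{lm})=C_{lm}\,\Lambda^1(W_m)\,C_{lm}.$$

The gates $C_{jk}$ and $C_{lm}$ commute, since they are disjoint or share only their control. The gate $C_{jk}$ commutes with $\Lambda^1(W_m)$ by the exchange law. So $C_{jk}$ commutes with $\Lambda^1(J_{lm})$. The gate $\Lambda^0(W_k)$ commutes with $\Lambda^1(J_{lm})$ by the first part of the proof. ∎

Let $K_c$ be the subgroup of $\mathcal C_n$ formed by the circuits that avoid the wire $c$ and have an even number of $T$ gates. By Lemmas 4.1.3 and 4.2.2 and by (6), it lies in $L_c^0L_c^1$ and normalises both factors.

**4.2.3. Proposition.** *Taking matrices gives an isomorphism $L_c^e\to SU(Q_c^e)$.*

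*Proof.* The morphism is surjective by Lemma 4.1.3. Let $z=\Lambda_c^e(g_1)\cdots\Lambda_c^e(g_r)$ lie in its kernel.

The product $g_1\cdots g_r$ is an element of $\mathcal C_{n-1}^+$ with trivial matrix, so it is trivial by hypothesis. By (6) and Lemma 4.2.2, we get

$$z\cdot\Lambda_c^{1-e}(g_1)\cdots\Lambda_c^{1-e}(g_r)=1.$$

So $z$ lies in $L_c^{1-e}$, and it is central in $L_c^e$.

The group $L_c^e$ is perfect, being generated by copies of $SU_4$. It is thus a perfect central extension of $SU_{2^{n-1}}$, with $2^{n-1}\ge8$. Theorem 3.2.2 gives the result. ∎

We denote the inverse isomorphism by $\lambda_c^e$. It commutes with conjugation by $K_c$, because $K_c$ normalises $L_c^e$.

**4.2.4. Lemma.** *For $c\ne d$, the morphisms $\lambda_c^e$ and $\lambda_d^f$ agree on $SU(Q_c^e\cap Q_d^f)$.*

*Proof.* By Lemma 4.1.3, this group is generated by the doubly controlled versions of the elements of $SU_2(j)$ and of the gates $J_{jk}$, with $j,k\notin\{c,d\}$.

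A doubly controlled element of $SU_2(j)$ is a gate on the three wires $c,d,j$. It is one of the given generators of both $L_c^e$ and $L_d^f$, so the two morphisms agree on it.

The doubly controlled $J_{jk}$ is the conjugate of the doubly controlled $W_k$ by $C_{jk}$. Since $C_{jk}\in K_c\cap K_d$, the two morphisms agree on it as well. ∎

### 4.3. The coherence theorem for circuits

**4.3.1. Theorem.** *Two Clifford+T circuits are related by identities on at most three qubits if and only if they have the same matrix and their numbers of $T$ gates have the same parity. For $n\ge4$, we have*

$$\mathcal C_n\simeq SU_{2^n}(D)\times\mathbb Z/2.$$

*Proof.* The conditions are necessary by 4.1.2, and they are sufficient for $n\le3$ by definition. It is enough to prove that $\mathcal C_n^+\to SU_{2^n}$ is an isomorphism for every $n\geq3$. This holds for $n=3$. Let $n\ge4$ and assume it for $n-1$, so that Section 4.2 applies.

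As in [7], we order the vertices of the cube by the reflected Gray code. Consecutive vertices differ in one bit, and every second step changes the same bit. So at most three bits vary within a window, and every window $I$ lies in some half-cube $Q_c^e$.

Let $\varphi_I$ be the restriction of $\lambda_c^e$ to $SU(I)$. By Lemma 4.2.4, it does not depend on the half-cube, so these morphisms are compatible with inclusions. Two disjoint edges of the cube lie in opposite half-cubes, so the corresponding images commute by Lemma 4.2.2. Proposition 3.1.2 gives a morphism

$$\varphi:SU_{2^n}\longrightarrow\mathcal C_n^+,$$

and the matrix of $\varphi(g)$ is $g$. It remains to prove that $\varphi$ is surjective.

Let $c$ and $d$ be the two most significant bits of the Gray code. Each of $Q_c^0$, $Q_c^1$ and $Q_d^1$ consists of consecutive vertices. By Lemma 3.1.1, the image of $\varphi$ therefore contains $L_c^0$, $L_c^1$ and $L_d^1$. In particular, it contains $K_c$.

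The group $K_c$ contains the gates $\mathrm{NOT}=HT^4H$ and the wire crossings on all wires other than $c$. Conjugating $L_d^1$ by these gives every $L_j^f$ with $j\ne c$. So the image contains $K_j$ for every wire $j$, and hence every $SU_4(k,l)$. By Lemma 4.1.3, it is all of $\mathcal C_n^+$. ∎

**4.3.2. The four-qubit equation.** For a nonempty $S\subseteq\{1,2,3,4\}$, let $T_S$ be a conjugate of one $T$ gate by CNOT gates that multiplies the basis vector $x$ by $\omega$ when $\sum_{j\in S}x_j$ is odd, and fixes it otherwise. For $x\ne0$, exactly eight of these fifteen sums are odd. So we have the identity

$$\prod_{\emptyset\ne S\subseteq\{1,2,3,4\}}T_S=1.\tag{7}$$

This is the known *spider-nest* identity, a form of which appears in [1]. Its left side has an odd number of $T$ gates.

**4.3.3. Corollary (Coherence theorem for Clifford+T circuits).** *There is a finite, computable set of equations on at most three qubits that, together with (7), is complete for Clifford+T circuits on any number of qubits. No set of equations on at most three qubits is complete.*

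*Proof.* For $n=1,2,3$, the group $G_n$ is a subgroup of index $1$, $2$, $4$ in $U_{2^n}$, defined by a condition on the determinant. Theorem 2.3.1 gives a finite presentation of $U_{2^n}$, and the Reidemeister–Schreier procedure turns it into a finite presentation of $G_n$.

The algorithm of [9] expresses the Schreier generators as circuits, and column reduction expresses each gate in terms of the Schreier generators. We thus compute a finite presentation of $G_n$ on the gates. Adding the equations $H^2=1$, $T^8=1$ and $C_{jk}^2=1$ makes it a presentation as a monoid. These finitely many equations imply all identities on at most three wires.

For $n\ge4$, Theorem 4.3.1 shows that the kernel of $\mathcal C_n\to G_n$ has order two, and that its nontrivial element is the left side of (7). So adding (7) gives a complete theory. Since this element is nontrivial in $\mathcal C_n$, equations on at most three qubits do not suffice, which recovers the lower bound of [6]. ∎

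## References

[1] M. Amy, J. Chen and N. J. Ross, *A finite presentation of CNOT-dihedral operators*, Electron. Proc. Theor. Comput. Sci. 266 (2018), 84–97.

[2] X. Bian and P. Selinger, *Generators and relations for $U_n(\mathbb Z[1/2,i])$*, Proceedings of QPL 2021.

[3] X. Bian and P. Selinger, *Generators and relations for 2-qubit Clifford+T operators*, Proceedings of QPL 2022, arXiv:2204.02217.

[4] K. S. Brown, *Cohomology of groups*, Graduate Texts in Mathematics 87, Springer, 1982.

[5] A. Clément, *A complete equational theory for real-Clifford+CH quantum circuits*, arXiv:2602.06644.

[6] A. Clément, N. Delorme and S. Perdrix, *Minimal equational theories for quantum circuits*, arXiv:2311.07476.

[7] A. Clément, N. Heurtel, S. Mansfield, S. Perdrix and B. Valiron, *A complete equational theory for quantum circuits*, arXiv:2206.10577.

[8] W. Fang, C. Heunen and R. Kaarsgaard, *Hadamard-Π: equational quantum programming*, 2025.

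[9] B. Giles and P. Selinger, *Exact synthesis of multiqubit Clifford+T circuits*, Phys. Rev. A 87 (2013), arXiv:1212.0506.

[10] S. E. M. Greylyn, *Generators and relations for the group $U_4(\mathbb Z[1/\sqrt2,i])$*, M.Sc. thesis, Dalhousie University, 2014.

[11] Y. Guiraud and P. Malbos, *Coherence in monoidal track categories*, Math. Structures Comput. Sci. 22 (2012).

[12] S. M. Li, N. J. Ross and P. Selinger, *Generators and relations for the group $O_n(\mathbb Z[1/2])$*, Proceedings of QPL 2021.

[13] J. Milnor, *Introduction to algebraic K-theory*, Annals of Mathematics Studies 72, Princeton University Press, 1971.

[14] P. Selinger, *Generators and relations for n-qubit Clifford operators*, Log. Methods Comput. Sci. 11 (2015).

[15] C. C. Squier, F. Otto and Y. Kobayashi, *A finiteness condition for rewriting systems*, Theoret. Comput. Sci. 131 (1994), 271–294.

[16] *Wielding quantum circuits*, arXiv:2612.08764, 2026.
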